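# The minimax rate of log-concave density estimation on every graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax squared Hellinger risk of the log-concave graphical model for every fixed undirected graph, and show that the maximum likelihood estimator (MLE) attains it. If the largest clique has size $\omega$, the rate is $n^{-4/5}$ for $\omega=1$, $n^{-2/3}(\log n)^{1/3}$ for $\omega=2$, and $n^{-2/(\omega+1)}$ for $\omega\ge3$. The risk bound is additive over cliques up to a factor $\log d$, so it is nearly linear in the dimension $d$ for sparse graphs. The graph need not be chordal or known. The complete graph gives the exact rate for ordinary log-concave density estimation, where a logarithmic gap had remained in every dimension $d\ge2$.

## 1. Introduction

Let $G$ be a graph on $[d]$, with set of maximal cliques $\mathcal C(G)$ and clique number $\omega(G)$. Following Kubjas, Kuznetsova, Robeva, Semnani and Sodomaco [1], let $\mathcal F_G$ be the class of upper semicontinuous densities
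$$f(x)=\exp\Big(-\sum_{C\in\mathcal C(G)}V_C(x_C)\Big),\qquad V_C:\mathbb R^C\to(-\infty,\infty]\ \text{convex}.$$
The complete graph gives all log-concave densities. We observe i.i.d. points $X_1,\dots,X_n$ with density $f_0$. Write $h^2(f,g)=\int(\sqrt f-\sqrt g)^2$, and let
$$\mathcal M_n(G)=\inf_{\bar f}\sup_{f_0\in\mathcal F_G}\mathbb E\,h^2(\bar f,f_0)$$
be the minimax risk. Unstructured log-concave estimation needs exponentially many samples in $d$ [3]. The basic question about $\mathcal F_G$ is whether the graph removes this obstacle.

### Previous results

The paper [1] proves that the MLE exists for chordal $G$ when $n>\omega(G)$, and conjectures this for all graphs. It proves consistency only for disjoint unions of cliques, and gives no rates. I know of no later rate that uses the structure of a general $G$. Rates governed by clique size are known in other models, such as Lipschitz Markov random fields with positive density [4].

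For the complete graph, the best bounds I know are due to Kim and Samworth [2] and Kur, Dagan and Rakhlin [3]. The rate for $d=1$ is $n^{-4/5}$ [2]. For $d\ge2$ the comparison is as follows.

| Dimension | Known lower bound [2] | Known upper bound | Exact rate (this paper) |
|---|---|---|---|
| $d=2$ | $n^{-2/3}$ | $n^{-2/3}\log n$ [2] | $n^{-2/3}(\log n)^{1/3}$ |
| $d=3$ | $n^{-1/2}$ | $n^{-1/2}\log n$ [2] | $n^{-1/2}$ |
| $d\ge4$ | $n^{-2/(d+1)}$ | $n^{-2/(d+1)}\log n$ [3] | $n^{-2/(d+1)}$ |

The authors of [3] conjectured that their logarithm is unnecessary.

### New results

Define
$$r_1(n)=n^{-4/5},\qquad r_2(n)=n^{-2/3}(\log n)^{1/3},\qquad r_k(n)=n^{-2/(k+1)}\quad(k\ge3),$$
and put $R_G(n)=\sum_{C\in\mathcal C(G)}r_{|C|}(n)$.

**Theorem 1 (upper bound).** Let $\mathfrak G$ be a nonempty set of graphs on $[d]$ with clique number at most $\omega$, and let $n>\omega$. Let $\hat f$ maximize the likelihood over $\mathcal F=\bigcup_{G\in\mathfrak G}\mathcal F_G$. For every log-concave density $f_0$ on $\mathbb R^d$,
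$$\mathbb E\,h^2(\hat f,f_0)\le 2\inf_{f\in\mathcal F}\mathrm{KL}(f_0\|f)+K_\omega\log(2d)\max_{G\in\mathfrak G}R_G(n),$$
where $K_\omega$ depends only on $\omega$. If $\mathfrak G=\{G\}$ and $f_0\in\mathcal F_G$, then also
$$\mathbb E\min\{1,\mathrm{KL}(\hat f\|f_0)\}\le K_\omega\log(2d)\,R_G(n).$$

No assumption is made on the support, smoothness or covariance of $f_0$.

**Theorem 2 (lower bound).** Let $\omega(G)\le\omega$ and $n\ge2$. If $D_1,\dots,D_m$ are pairwise disjoint cliques of $G$, then
$$\mathcal M_n(G)\ge c_\omega\min\Big\{1,\sum_{i}r_{|D_i|}(n)\Big\},$$
where $c_\omega>0$ depends only on $\omega$.

**Corollary 3.** Let $n>\omega(G)$.

(a) For every fixed graph, $\mathcal M_n(G)$ is of exact order $r_{\omega(G)}(n)$, and the MLE attains this order.

(b) With constants depending only on the maximum degree of $G$,
$$c\min\{1,R_G(n)\}\le\mathcal M_n(G)\le K\log(2d)\,R_G(n).$$

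*Proof.* Note that $r_k=O(r_{k+1})$. For (a), apply Theorem 2 to one largest clique. For (b), repeatedly select a largest maximal clique disjoint from those already selected. Every maximal clique meets a selected clique at least as large, and each selected clique meets boundedly many maximal cliques. ∎

For example, on paths, cycles and grids, squared Hellinger error $\varepsilon$ takes $(d/\varepsilon)^{3/2}$ samples, up to logarithms. Treewidth plays no role.

We also settle the existence conjecture of [1] and extend its consistency result to all graphs.

**Theorem 4.** Let $G$ be any graph, and let the sampling distribution $P$ have a density.

(a) The MLE over $\mathcal F_G$ almost surely exists and is unique if $n>\omega(G)$. It does not exist if $n\le\omega(G)$.

(b) If $P$ has a finite first moment, the MLE converges almost surely in $L^1$ to the unique maximizer of $\int\log f\,dP$ over $\mathcal F_G$.

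The dependence on $n$ is sharp. I do not know whether the factor $\log(2d)$ is needed, and for graphs of unbounded degree the bounds may differ further in their dependence on $d$.

### Outline

The proof of Theorem 1 has four steps.

1. Each potential of the MLE obeys a bound that does not depend on the rest of the graph (Section 3).
2. Truncated potentials have small bracketing entropy (Sections 4 and 5).
3. Truncating all potentials at once adds little mass (Section 6).
4. Resampling the data, conditionally on a finite description of the potentials, makes the errors add over cliques (Section 7).

## 2. Notation and standard facts

We write $Pg=\int g\,dP$. The empirical measure is $P_n$, and $\bar X$ is the sample mean. Constants $c>0$, and those in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $\omega$, or on $k$ in $k$-dimensional statements. All selections are taken to be measurable.

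**(F1)** Marginals of log-concave functions are log-concave (Prékopa's theorem).

**(F2)** A log-concave density $g$ on $\mathbb R^m$ with mean $\mu$ satisfies
$$-\log g(\mu)\le-\int g\log g\le m-\log\sup g.$$
The first inequality is Jensen's; for the second see [5]. In particular, $\sup g\le e^mg(\mu)$.

**(F3)** A log-concave density on $\mathbb R^m$ that is isotropic (mean zero, identity covariance) is at most $K_me^{-c_m|z|}$ [2]. For $m=1$ it is at most $1$ and gives mass at least $1/e$ to $[0,\infty)$ [6].

**(F4)** The convex functions on a fixed box in $\mathbb R^m$ that are bounded by $B$ and $B$-Lipschitz have sup-norm entropy $O((B/\eta)^{m/2})$ at scale $\eta$ (Bronshtein; see [7, §2.7]).

**(F5)** The compact convex subsets $A$ of $[0,1]^k$ are covered by brackets $A^-\subseteq A\subseteq A^+$ with $\operatorname{vol}(A^+\setminus A^-)\le\epsilon$. The logarithm of the number of brackets is $O(\epsilon^{-(k-1)/2}+\log(2/\epsilon))$ [7, §2.7].

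## 3. The estimator

**Lemma 5.** Suppose that the points $(X_i)_C$ affinely span $\mathbb R^C$ for every $C\in\mathcal C(G)$. Then the MLE over $\mathcal F_G$ exists, is unique, and has mean $\bar X$. It can be written as
$$\hat f(x)=\exp\Big(-b-\langle a,x-\bar X\rangle-\sum_CW_C(x_C)\Big),\tag{1}$$
where each $W_C:\mathbb R^C\to[0,\infty]$ is convex and lower semicontinuous, has bounded domain, and satisfies
$$W_C(\bar X_C)=0,\qquad P_nW_C\le|C|.\tag{2}$$
Moreover, $\mathrm{KL}(\hat f\|f)\le P_n\log(\hat f/f)$ for all $f\in\mathcal F_G$.

*Proof.* **Existence.** We use tent functions, as in [1]. For heights $y=(y_{C,i})$, let $W_C^y$ be the largest convex function with $W_C^y((X_i)_C)\le y_{C,i}$ for all $i$. Its domain is the convex hull of the projected sample, and there it is $1$-Lipschitz in $y$ for the sup norm. The domain $\Pi$ of $\sum_CW_C^y$ is compact. It contains a ball of some radius $\rho>0$ about $\bar X$, since each $\bar X_C$ is interior to the corresponding hull.

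Take any $f\in\mathcal F_G$ that is positive on the sample. Replace each $V_C$ by the tent with the same sample values, and renormalize. This does not decrease the likelihood. Then subtract from each tent a supporting affine function at $\bar X_C$. It therefore suffices to minimize the continuous function
$$\Phi(a,y)=s+\log\int_\Pi e^{-\langle a,x-\bar X\rangle-\sum_CW^y_C(x_C)}dx,\qquad s=\frac1n\sum_{C,i}y_{C,i},$$
over the closed set where $y\ge0$ and $W_C^y(\bar X_C)=0$ for all $C$.

On $\Pi$ we have $\sum_CW_C^y\le ns$. By convexity, this sum is at most $n$ within distance $\rho/(1+s)$ of $\bar X$. Hence
$$\Phi(a,y)\ge s-n+\log\int_{|v|\le\rho/(1+s)}e^{-\langle a,v\rangle}dv.$$
The integral is at least the volume of the ball. So on a sublevel set of $\Phi$, first $s$ and then $a$ is bounded. A minimizer exists, and it gives (1).

**Uniqueness.** If two maximizers differed on a set of positive measure, their normalized geometric mean would have larger likelihood, by Cauchy–Schwarz. Upper semicontinuous log-concave densities that agree almost everywhere are equal.

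**The bounds.** Let $\hat P$ have density $\hat f$. Differentiating the likelihood in $a$ shows that $\hat P$ has mean $\bar X$. Differentiating along $(1+t)W_C$ gives $P_nW_C=\hat PW_C$.

By (F1), the $C$-marginal of $\hat f$ has the form $\hat f_C=e^{-W_C-U}$ with $U$ convex. Jensen's inequality gives $\hat PU\ge U(\bar X_C)=-\log\hat f_C(\bar X_C)$. By (F2),
$$\hat PW_C\le-\int\hat f_C\log\hat f_C+\log\hat f_C(\bar X_C)\le|C|.$$

For the last claim we may assume that $f$ is positive on the sample. Then $\log(\hat f/f)$ is bounded on $\Pi$. The log-likelihood of the density proportional to $\hat f^{1-t}f^t$ has nonpositive right derivative at $t=0$, and this is the claimed inequality. ∎

*Proof of Theorem 4(a).* If $n>\omega(G)$, Lemma 5 applies almost surely. If $n\le\omega(G)$, the projection of the sample to a largest clique lies in a hyperplane. Take Gaussians on that clique concentrating on the hyperplane, times independent standard Gaussians on the other coordinates. Their likelihood is unbounded. ∎

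## 4. Entropy of truncated convex functions

Let $\mathcal T_k$ consist of the functions $W\wedge1$, where $W:[0,1]^k\to[0,\infty]$ is convex and lower semicontinuous. Put
$$p=2\quad(k\le2),\qquad p=\frac{2k+1}{2k-2}\quad(k\ge3),$$
and
$$H_1(\epsilon)=\epsilon^{-1/4},\qquad H_2(\epsilon)=\epsilon^{-1/2}\sqrt{\log(e/\epsilon)},\qquad H_k(\epsilon)=\epsilon^{-(k-1)/2}\quad(k\ge3).$$
Then $H_k(r_k(n))\asymp nr_k(n)$. The *width* of a bracket is its upper function minus its lower function.

**Proposition 6.** For $0<\epsilon<1$, the class $\mathcal T_k$ is covered by $\exp(O(H_k(\epsilon)))$ brackets with values in $[0,1]$, whose widths $\Delta$ satisfy $\int\Delta^p\lesssim\epsilon$.

For $k\ne2$ this can also be deduced from Gao and Wellner [8, Theorem 1.5]. For $k=2$ their bound has the logarithm to the power $3/2$, and we need the power $1/2$. Our proof works with Legendre transforms.

To *split a class at cost $H$* means to partition it into at most $e^H$ groups. Costs add under common refinement. Let $\Psi_k$ be the class of convex functions $\psi(u,t)$ on $\mathbb R^{k-1}\times\mathbb R$ that are $1$-Lipschitz in each coordinate and have $|\psi(0,0)|\le1$.

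**Lemma 7.** For $0<\eta\le\delta\le1$, the class $\Psi_k$ splits at cost $O(\delta^{1/2}\eta^{-k/2}+\log(2/\delta))$ into groups of sup-norm diameter at most $2\eta$ on the strip $[-1,1]^{k-1}\times[0,\delta]$.

*Proof.* First split so that the functions $\psi(\cdot,0)$ in a group differ by at most $\delta$ on $[-1,1]^{k-1}$. By (F4) this costs $O(\delta^{-(k-1)/2}+\log(2/\delta))$, which is within the bound.

Suppose that $\psi_1,\dots,\psi_M$ lie in one group and are pairwise more than $\eta$ apart on the strip. Let $m=\lceil\delta^{-1/2}\rceil$. For $\alpha\in[M]^m$ define
$$\Phi_\alpha(u,s)=\max_{1\le j\le m}\Big\{\psi_{\alpha_j}\big(u,\delta(s-4j)\big)+\delta\big(s^2-(s-4j)^2\big)\Big\}.$$
This function is convex, since the added terms are affine in $s$.

For $u\in[-1,1]^{k-1}$ and $s\in[4j,4j+1]$, the $j$th term is at least $\psi_{\alpha_j}(u,0)+\delta(s^2-2)$. For $i\ne j$ put $y=|s-4i|\ge3$. The $i$th term is at most $\psi_{\alpha_j}(u,0)+\delta(s^2+1+y-y^2)$, which is smaller. Thus the $M^m$ functions $\Phi_\alpha$ are pairwise more than $\eta$ apart on $[-1,1]^{k-1}\times[0,5m]$.

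After the substitution $s=m\sigma$, they are $O(1)$-bounded and $O(1)$-Lipschitz on a fixed box, because $m^2\delta\le4$. By (F4), $m\log M\lesssim\eta^{-k/2}$. ∎

*Proof of Proposition 6.* Put $A_W=\{W\le1\}$. If this set is empty, then $W\wedge1=1$, and one bracket suffices. Otherwise define
$$\phi_W(\xi)=\sup_{x\in A_W}\{\langle\xi,x\rangle-W(x)\}.$$
We first split the functions $W$ at cost $O(H_k(\epsilon))$ so that, within each group,
$$|\phi_W(\xi)-\phi_{W'}(\xi)|\lesssim\big(\epsilon(1+|\xi|_\infty)\big)^{1/p}\qquad\text{for }|\xi|_\infty\le1/\epsilon.\tag{3}$$

**Step 1: reduction to strips.** On $|\xi|_\infty\le1$, (F4) gives (3) at cost $O(\epsilon^{-k/(2p)})=O(H_k(\epsilon))$.

For $|\xi|_\infty\ge1$ put $t=1/|\xi|_\infty$ and $\zeta=t\xi$. Then
$$t\phi_W(\xi)=\sup_{x\in A_W}\{\langle\zeta,x\rangle-tW(x)\}.$$
Fix one coordinate of $\zeta$ to be $\pm1$, which can be done in $2k$ ways, and call the remaining coordinates $u$. The right side is then a function in $\Psi_k$.

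It therefore suffices, for each dyadic $\delta\in[\epsilon,1]$, to obtain groups of diameter $O(\eta_\delta)$ on $[-1,1]^{k-1}\times[\delta/2,\delta]$, where $\eta_\delta=\delta(\epsilon/\delta)^{1/p}$. Lemma 7 does this at cost
$$O\big(\epsilon^{-k/(2p)}\delta^{(1-k+k/p)/2}+\log(2/\delta)\big).$$
The exponent of $\delta$ is positive for $k=1$ and negative for $k\ge3$. In both cases the sum over $\delta$ is $O(H_k(\epsilon))$.

**Step 2: the case $k=2$.** Put $L=\log(e/\epsilon)$. Now $\eta_\delta=\sqrt{\epsilon\delta}$, and Lemma 7 costs $O(\epsilon^{-1/2})$ per strip. Use it only for the $O(\log(2L))$ strips with $\delta<L^3\epsilon$.

Cut each remaining strip into equal rectangles $Q=I\times[\delta/2,\delta]$ with $|I|=w\asymp\sqrt{\delta/L}$. Altogether there are $O(\epsilon^{-1/2}/L)$ rectangles. With $t_0=3\delta/4$, define
$$\Gamma(u)=\big[\psi(u+4w,t_0)+\psi(u-4w,t_0)-2\psi(u,t_0)\big]+\big[\psi(u,\tfrac{5\delta}4)+\psi(u,\tfrac\delta4)-2\psi(u,t_0)\big].$$
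The integral of the first bracket over $[-1,1]$ telescopes, and is at most $32w^2$. The integral of the second is at most $\delta\beta_\delta/2$, where, using right derivatives,
$$\beta_\delta=\int_{-1}^1\big[\partial_t\psi(u,\tfrac{5\delta}4)-\partial_t\psi(u,\tfrac\delta4)\big]du.$$
The intervals $[\delta/4,5\delta/4]$ have bounded overlap, and $\partial_t\psi$ is bounded and increasing in $t$. Hence $\sum_\delta\beta_\delta\lesssim1$.

For each $Q$, let $u_Q$ minimize $\Gamma$ on $I$, and put $\Gamma_Q=\Gamma(u_Q)$. Then
$$\sum_\delta\sum_Q\frac{\Gamma_Q}{\eta_\delta}\lesssim\sum_\delta\frac{w+\delta\beta_\delta/w}{\sqrt{\epsilon\delta}}\lesssim\epsilon^{-1/2}\sum_\delta\big(L^{-1/2}+\beta_\delta L^{1/2}\big)\lesssim H_2(\epsilon).\tag{4}$$

Subtract from $\psi$ a supporting affine function at $(u_Q,t_0)$. The remainder lies in $[0,\Gamma_Q]$ on the diamond with vertices $(u_Q\pm4w,t_0)$ and $(u_Q,t_0\pm\delta/2)$. The rectangle $Q$ lies in the concentric copy of this diamond scaled by $3/4$. So, after rescaling $Q$ to the unit square, the remainder is $O(\Gamma_Q)$-Lipschitz there.

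For each $Q$, record the integer $\lceil\Gamma_Q/\eta_\delta\rceil$, and record the affine function to accuracy $\eta_\delta$. This costs $O(L)$ per rectangle, so $O(\epsilon^{-1/2})$ in total. By (F4), recording the remainder to accuracy $\eta_\delta$ then costs $O(\lceil\Gamma_Q/\eta_\delta\rceil)$. By (4), the total cost is $O(H_2(\epsilon))$. This proves (3).

**Step 3: brackets.** Split further by (F5), so that all sets $A_W$ in a group lie in one bracket $[A^-,A^+]$. In a group put $A_0=\bigcap A_W$ and $\overline W=\sup W$. On the convex set $A_0\supseteq A^-$, the function $\overline W$ is convex with values in $[0,1]$. Its variation along any line is at most $2$, so
$$\int_{A_0}|\nabla\overline W|_\infty\le2k.\tag{5}$$

Let $x$ be an interior point of $A_0$ where $\xi=\nabla\overline W(x)$ exists. Choose $W_i$ in the group with $W_i(x)\to\overline W(x)$, and choose $\xi_i\in\partial W_i(x)$. The inequality $\overline W(y)\ge W_i(x)+\langle\xi_i,y-x\rangle$ shows that the $\xi_i$ are bounded, and that each limit point is a subgradient of $\overline W$ at $x$. Thus $\xi_i\to\xi$. For any $W$ in the group,
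$$W(x)\ge\langle\xi_i,x\rangle-\phi_W(\xi_i)=W_i(x)+\phi_{W_i}(\xi_i)-\phi_W(\xi_i).$$
If $|\xi|_\infty<1/\epsilon$, then (3) gives
$$0\le\overline W(x)-W(x)\lesssim\big(\epsilon(1+|\xi|_\infty)\big)^{1/p}.$$
If $|\xi|_\infty\ge1/\epsilon$, this bound is trivial.

Use this bracket, intersected with $[0,1]$, at all such $x$. Use the value $1$ outside $A^+$. Use $[0,1]$ on the remaining set, which has volume at most $\epsilon$. By (5), $\int\Delta^p\lesssim\epsilon$. ∎

## 5. Approximating one truncated potential

In Sections 5–7, $P$ has the log-concave density $f_0$ and covariance $\Sigma$. After a translation its mean is $0$. We assume $d\le n$. Otherwise $R_G(n)\gtrsim d/n>1$, and Theorem 1 is trivial.

Let $\mathcal K$ be the family of nonempty subsets of $[d]$ of size at most $\omega$, so that $|\mathcal K|\le d^\omega$. For $C\in\mathcal K$, $z\in\mathbb R^C$ and $x\in\mathbb R^d$, put
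$$|z|_C=|\Sigma_{CC}^{-1/2}z|,\qquad\|x\|=\max_{C\in\mathcal K}|x_C|_C.$$
Let $q_C$ be the density of the $C$-marginal of $P$ with respect to $d\lambda_C=(\det\Sigma_{CC})^{-1/2}dz$. By (F3), $q_C(z)\lesssim e^{-c|z|_C}$.

Fix $\Lambda=K_0\log(2d)$, where $K_0=K_0(\omega)\ge2$ is sufficiently large. Define
$$J_C(x)=\inf\{j\in\{1,2,\dots\}:\ \|x\|\le j\Lambda,\ \ q_C(x_C)\ge e^{-j\Lambda}\},$$
which is finite $P$-almost surely. Let $\mathcal U_k$ be the class of functions
$$x\mapsto W(x_C)\wedge J_C(x),$$
where $|C|=k$ and $W:\mathbb R^C\to[0,\infty]$ is convex and lower semicontinuous.

**Lemma 8.** For each $k\le\min(\omega,d)$ there is a map $\pi:\mathcal U_k\to\mathcal U_k$, taking at most $\exp(O(nr_k(n)))$ values, such that
$$\mathbb E\sup_{u\in\mathcal U_k}|(P_n-P)(u-\pi u)|\lesssim r_k(n).$$

*Proof.* **Step 1: a density bound.** Let $X\sim P$ and $Z=\Sigma_{CC}^{-1/2}X_C$. We claim that
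$$\mathbb P(Z\in dz,\ J_C(X)=j)\lesssim e^{-c|z|-4j}dz.\tag{6}$$
For $j=1$ this is (F3). For $j\ge2$, the event implies $q_C(X_C)<e^{-(j-1)\Lambda}$ or $\|X\|>(j-1)\Lambda$. The first alternative contributes density at most $q_C^{1/2}e^{-(j-1)\Lambda/2}$.

In the second alternative, one of at most $\omega d^\omega$ fixed linear functionals $\xi$ of $X$, each with variance one, exceeds $(j-1)\Lambda/\sqrt\omega$ in absolute value. Let $Z'$ be the normalized residual from the linear regression of $\xi$ on $Z$, omitted if that residual vanishes. Then $(Z,Z')$ is isotropic and log-concave, and $|\xi|\le|(Z,Z')|$. By (F3), each $\xi$ contributes density $O(e^{-c|z|-c(j-1)\Lambda})$. Taking $K_0$ large proves (6).

**Step 2: brackets.** Tile $\mathbb R^k$ by unit cubes $Q$ with centres $z_Q$. On $\{Z\in Q,J_C=j\}$ we have $u=j\,((W/j)\wedge1)$. Apply Proposition 6 there with parameter
$$\epsilon_{Q,j}=\epsilon\,e^{c|z_Q|/2+j},$$
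where $c$ is the constant in (6). Use the trivial bracket if $\epsilon_{Q,j}\ge1$. The combined brackets have widths satisfying
$$P(\Delta^pe^\Delta)\lesssim\sum_{Q,j}j^2e^je^{-c|z_Q|-4j}\epsilon_{Q,j}\lesssim\epsilon.\tag{7}$$
We have $H_k(t\epsilon)\le t^{-1/4}H_k(\epsilon)$ for $1\le t<1/\epsilon$. So the logarithm of the number of brackets is $O(\log d+H_k(\epsilon))$, where $\log d$ accounts for the choice of $C$.

**Step 3: chaining.** We use Ossiander's adaptive truncation [9], in $L^p$. Put $r=r_k(n)$. Let $\gamma=3/4$ for $k\le2$ and $\gamma=(k-1)/2$ for $k\ge3$. In all cases $\gamma(p-1)=3/4$.

Apply Step 2 with $\epsilon=2^{-i}r$ for $i\ge0$, and take common refinements. This gives nested partitions $\mathcal P_i$ of $\mathcal U_k$ with
$$\log(2|\mathcal P_i|)\lesssim nr\,2^{\gamma i}.$$
Let $\pi_iu$ be a fixed representative of the cell of $u$, and set $\pi=\pi_0$. Let $\Delta_i$ be the minimum of the widths of the brackets of $u$ at levels $0,\dots,i$.

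Put $\tau_i=2^{-(1+\gamma)i/p}$, and let $\nu(x)$ be the first $i$ with $\Delta_i(x)>\tau_i$, or $\infty$ if there is none. Define
$$g_i=(\pi_{i+1}u-\pi_iu)\mathbf 1_{\{\nu>i\}},\qquad e_i=\Delta_i\mathbf 1_{\{\nu=i\}}.$$
Then $u-\pi u=\sum_ig_i+\sum_i(u-\pi_iu)\mathbf 1_{\{\nu=i\}}$, so
$$|(P_n-P)(u-\pi u)|\le\sum_{i\ge0}\big(|(P_n-P)g_i|+|(P_n-P)e_i|+2Pe_i\big).\tag{8}$$

Let $\chi(y)=e^y-1-y$. Since $\log Pe^{\pm(g-Pg)/\tau}\le P\chi(|g|/\tau)$, every finite class $\mathcal G$ satisfies
$$\mathbb E\max_{g\in\mathcal G}|(P_n-P)g|\le\tau\Big(\frac{\log(2|\mathcal G|)}n+\max_{g\in\mathcal G}P\chi(|g|/\tau)\Big).\tag{9}$$
For $e_0$, use (9) with $\tau=1$. By (7), its contribution is $O(r)$.

The functions $g_i$ and $e_{i+1}$ depend only on the cell in $\mathcal P_{i+1}$. In absolute value they are at most $\Delta_i\mathbf 1_{\{\Delta_i\le\tau_i\}}$. Use (9) with $\tau=\tau_i$, and $\chi(y)\le y^p$ on $[0,1]$. Also, $Pe_i\le\tau_i^{1-p}P\Delta_i^p$. These three terms together contribute
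$$O\big(r\,2^{\gamma i}\tau_i+r\,2^{-i}\tau_i^{1-p}\big)=O\big(r\,2^{-i/(4p)}\big).$$
Summing over $i$ in (8) proves the lemma. ∎

## 6. Truncating all potentials at once

Let $\mathcal E$ be the event on which both of the following hold:

- $\|\bar X\|\le1/16$.
- For each $C\in\mathcal K$, every closed halfspace of $\mathbb R^C$ meeting $\{|z|_C\le1/8\}$ contains at least $n/5$ of the projected sample points.

By (F3), each such halfspace has probability at least $1/e-1/8>0.24$. By (F3) and Rosenthal's inequality, $\mathbb E|\bar X_C|_C^{2\omega+2}\lesssim n^{-\omega-1}$. The Vapnik–Chervonenkis inequality, Markov's inequality and a union bound over $|\mathcal K|\le n^\omega$ sets give
$$\mathbb P(\mathcal E^c)\lesssim1/n.\tag{10}$$

Choose $\hat G\in\mathfrak G$ with $\hat f\in\mathcal F_{\hat G}$. Write $\mathcal C=\mathcal C(\hat G)$ and $N=|\mathcal C|$, so that $d/\omega\le N\le d^\omega$. Represent $\hat f$ as in (1), and put $h=h(\hat f,f_0)$. For a constant $K$, define
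$$\tilde f(x)=\exp\Big(-b-\langle a,x-\bar X\rangle-\sum_{C\in\mathcal C}\min\{W_C(x_C),K\Lambda J_C(x)\}\Big)\ \ge\ \hat f(x).$$

**Lemma 9.** If $K=K(\omega)$ is sufficiently large, then on $\mathcal E$,
$$|\langle a,v\rangle|\lesssim N\|v\|\quad\text{for all }v,\qquad\text{and}\qquad\int\sqrt{\tilde ff_0}\le1-\frac{h^2}4.$$

*Proof.* **Step 1: bounds near the mean.** Suppose that $W_C(z)>5\omega$ for some $z$ with $|z|_C\le1/8$. By separation, $W_C>5\omega$ on a closed halfspace containing $z$. On $\mathcal E$ this contradicts (2). Hence
$$W_C(z)\le5\omega\qquad\text{whenever }|z-\bar X_C|_C\le1/16.\tag{11}$$
For $\|v\|\le1/16$, combine (11) with the bound $\hat f(\bar X\pm v)\le e^d\hat f(\bar X)$ from (F2). This gives $|\langle a,v\rangle|\le6\omega N$, which is the first assertion. It follows that
$$\hat f(\bar X+v)\ge e^{-12\omega N}\sup\hat f\qquad(\|v\|\le1/16).\tag{12}$$

**Step 2: clique marginals are not too peaked.** Let $D\in\mathcal C$, and let $\hat q_D$ be the $\lambda_D$-density of the $D$-marginal of $\hat f$. For $|w|_D\le1/16$, put $v=\Sigma_{[d],D}\Sigma_{DD}^{-1}w$. Then $v_D=w$ and $\|v\|^2\le v^{\top}\Sigma^{-1}v=|w|_D^2$.

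Take $t=1/(2N)$. Log-concavity and (12) give
$$\hat f\big((1-t)x+t(\bar X+v)\big)\ge e^{-6\omega}\hat f(x).$$
Integrate over the coordinates outside $D$, and use $(1-t)^d\ge e^{-\omega}$:
$$\hat q_D\big((1-t)z+t(\bar X_D+w)\big)\ge e^{-7\omega}\hat q_D(z).$$
Integrating over $w$ yields
$$\sup\hat q_D\lesssim N^\omega.\tag{13}$$

**Step 3: deleting potentials.** For a nonempty $T\subseteq\mathcal C$, let $F_T$ be the right side of (1) with the terms $W_C$, $C\in T$, deleted. We claim that there is $K_1=K_1(\omega)$ such that, for all $D\in T$, $j\ge1$ and $x_D\in\mathbb R^D$,
$$(\det\Sigma_{DD})^{1/2}\int F_T(x)\,\mathbf 1\{|x_C|_C\le j\Lambda\ \text{for all }C\in T\}\,dx_{[d]\setminus D}\le e^{K_1|T|j\Lambda}.\tag{14}$$

Put $U=\bigcup_{C\in T}C$, so that $|U|\le\omega|T|$. The function $m(x_U)=\int F_T\,dx_{[d]\setminus U}$ is log-concave. It is finite, because each coordinate outside $U$ is confined by an undeleted potential. The $U$-marginal of $\hat f$ is $\hat f_U=m\exp(-\sum_{C\in T}W_C)$.

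Take $x_U$ in the region of integration, and put
$$\theta=\frac1{32j\Lambda},\qquad x'=\bar X_U+\theta(x_U-\bar X_U).$$
Then (11) applies to $x'_C$ for each $C\in T$. Applying (F2) in dimension $|U|$ gives
$$m(x')\le e^{5\omega|T|}\hat f_U(x')\le e^{6\omega|T|}m(\bar X_U).$$
By log-concavity,
$$m(x_U)\le m(x')\Big(\frac{m(x')}{m(\bar X_U)}\Big)^{1/\theta-1}\le e^{6\omega|T|/\theta}\hat f_U(x').$$
Integrate over $x_{U\setminus D}$. The Jacobian is at most $\theta^{-\omega|T|}\le e^{\omega|T|/\theta}$. So the left side of (14) is at most $e^{7\omega|T|/\theta}\sup\hat q_D$. Now (13) and $\log N\le\omega\Lambda$ prove (14).

**Step 4: truncation occurs only where $\hat f$ loses mass.** Put $E_D=\{\hat q_D\le q_D/4\}$. Hellinger distance decreases under marginalization, so
$$\int_{E_D}q_D\,d\lambda_D\le4\int\big(\sqrt{q_D}-\sqrt{\hat q_D}\big)^2d\lambda_D\le4h^2.\tag{15}$$
Suppose that $W_D(x_D)>K\Lambda J_D(x)$. Apply (14) with $T=\{D\}$ and $j=J_D(x)$. For $K\ge K_1+3$ it gives
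$$\hat q_D(x_D)\le e^{(K_1-K)j\Lambda}\le q_D(x_D)/4.$$
Thus $x_D\in E_D$.

**Step 5: the added mass.** For nonempty $T$ and $j\ge1$, let $\Omega_{T,j}$ be the set of $x$ with
$$\{C\in\mathcal C:W_C(x_C)>K\Lambda J_C(x)\}=T,\qquad\max\{1,\lceil\|x\|/\Lambda\rceil\}=j.$$
Outside these sets, $\tilde f=\hat f$.

Fix $D\in T$. On $\Omega_{T,j}$ we have $x_D\in E_D$, $J_C(x)\ge j$ for all $C$, and $e^{-\Lambda J_D(x)}\le q_D(x_D)$. Hence
$$\tilde f(x)\le F_T(x)\,q_D(x_D)\,e^{-(K-1)|T|j\Lambda}.$$
By (14) and (15),
$$\int_{\Omega_{T,j}}\tilde f\le4h^2e^{-(K-1-K_1)|T|j\Lambda}.$$
There are at most $N^s\le e^{\omega s\Lambda}$ sets $T$ of size $s$. Summing over $T$ and $j$, with $K$ sufficiently large, gives
$$\alpha:=\int(\tilde f-\hat f)\le h^2/16.$$

Therefore $\|\sqrt{\tilde f}-\sqrt{\hat f}\|_2\le\sqrt\alpha\le h/4$, and so $\|\sqrt{\tilde f}-\sqrt{f_0}\|_2\ge3h/4$. Finally,
$$\int\sqrt{\tilde ff_0}=\tfrac12\Big(2+\alpha-\big\|\sqrt{\tilde f}-\sqrt{f_0}\big\|_2^2\Big)\le1-\frac{h^2}4.\qquad\blacksquare$$

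## 7. Proof of Theorem 1

We bound the likelihood ratio by the entropy of a finite description plus the fluctuation that remains. A bound of this form for Gaussian models appears in Mourtada [10]. The change of measure is in the spirit of Russo and Zou [11].

Put $R=\max_{G\in\mathfrak G}R_G(n)$ and $N^*=\max_{G\in\mathfrak G}|\mathcal C(G)|$. Since $nr_k(n)\gtrsim\log n$, we have $N^*\log n\lesssim nR$. For $C\in\mathcal C$ put
$$u_C=\frac{W_C}{K\Lambda}\wedge J_C\in\mathcal U_{|C|}.$$

**A finite description.** Define a statistic $S$ of the sample $\mathbf X$. Off $\mathcal E$ it takes one special value. On $\mathcal E$ it records:

- the graph $\hat G$;
- the functions $\pi u_C$ for $C\in\mathcal C$;
- the cell containing $\bar X$ in a fixed partition of $\{\|x\|\le1\}$ into at most $(5n)^d$ sets of $\|\cdot\|$-diameter at most $1/n$.

A graph is determined by its maximal cliques, so there are at most $d^{\omega N^*}$ choices of $\hat G$. By Lemma 8, $S$ takes at most $e^{O(nR)}$ values. Writing $\varpi(s)=\mathbb P(S=s)$, we get
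$$\mathbb E\log\frac1{\varpi(S)}\lesssim nR.\tag{16}$$

**Resampling.** Let $\mathbf X'$ be a conditionally independent copy of $\mathbf X$ given $S$, with empirical measure $P_n'$ and mean $\bar X'$. Unconditionally, $\mathbf X'$ is an i.i.d. sample from $P$. Given $\mathbf X$, its law has density at most $1/\varpi(S)$ with respect to $P^{\otimes n}$.

On $\mathcal E$, Jensen's inequality and Lemma 9 therefore give
$$\begin{aligned}
\mathbb E\Big[P_n'\log\frac{\tilde f}{f_0}\,\Big|\,\mathbf X\Big]
&\le\frac2n\log\mathbb E\Big[\prod_{i=1}^n\sqrt{\tilde f(X_i')/f_0(X_i')}\,\Big|\,\mathbf X\Big]\\
&\le-\frac{h^2}2+\frac2n\log\frac1{\varpi(S)}.
\end{aligned}$$
Put $\mathcal L=P_n\log(\hat f/f_0)$. Since $\hat f\le\tilde f$, it follows from (16) that
$$\mathbb E\,\mathbf 1_{\mathcal E}\Big(\mathcal L+\frac{h^2}2\Big)\le O(R)+\mathbb E\,\mathbf 1_{\mathcal E}(P_n'-P_n)\Big(\log f_0+\langle a,\cdot\rangle+K\Lambda\sum_{C\in\mathcal C}u_C\Big).\tag{17}$$

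We bound the last expectation in three parts.

1. The functions $\log f_0$ and $\sum_C\pi u_C$ are $P$-integrable and are determined by $S$, as is $\mathbf 1_{\mathcal E}$. The two samples have the same law given $S$. So these functions contribute exactly zero.

2. The two samples have the same value of $S$, so $\|\bar X'-\bar X\|\le1/n$ on $\mathcal E$. By Lemma 9, the linear term contributes $O(N^*/n)=O(R)$.

3. Let $N_k$ be the largest number of maximal cliques of size $k$ in a graph of $\mathfrak G$, so that $N_kr_k(n)\le R$. Apply Lemma 8 to each of the two samples. The remainders $u_C-\pi u_C$ contribute $O(\Lambda\sum_{k\le\omega}N_kr_k(n))=O(\Lambda R)$.

Thus
$$\mathbb E\,\mathbf 1_{\mathcal E}(\mathcal L+h^2/2)\le O(\Lambda R).\tag{18}$$

**Conclusion.** Take $f\in\mathcal F$ with $\mathrm{KL}(f_0\|f)<\infty$, and put $\mathcal L_f=P_n\log(f/f_0)\le\mathcal L$. Then $\mathbb E\mathcal L_f=-\mathrm{KL}(f_0\|f)$ and $\mathbb E(\mathcal L_f)_+\le n^{-1}\mathbb Ee^{n\mathcal L_f}\le1/n$. Hence
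$$\mathbb E\,\mathbf 1_{\mathcal E}\mathcal L\ge-\mathrm{KL}(f_0\|f)-1/n.$$
Together with (18), (10) and $h^2\le2$, this proves the Hellinger bound.

If $\mathfrak G=\{G\}$ and $f_0\in\mathcal F_G$, Lemma 5 gives $\mathrm{KL}(\hat f\|f_0)\le\mathcal L$. The second bound then follows from (18) and (10). ∎

## 8. Proof of Theorem 2

Let $\rho$ denote Hamming distance.

**Lemma 10.** For each $k$ and all $n\ge n_0(k)$, there are $M\asymp nr_k(n)$ and upper semicontinuous log-concave densities $g_\sigma$ on $\mathbb R^k$, indexed by $\sigma\in\{\pm1\}^M$, such that
$$h^2(g_\sigma,g_{\sigma'})\asymp\rho(\sigma,\sigma')/n.$$

*Proof.* We start with an even log-concave function and disjoint sets $\pm B_1,\dots,\pm B_M$. We modify the function on each $\sigma_iB_i$ and normalize. The two possible modifications at each $i$ are mirror images, so the normalizing constant does not depend on $\sigma$. It will be of order one. It therefore suffices that each modification has squared Hellinger size of order $1/n$.

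**Case $k\ge3$.** As in [2, 3], remove caps from the unit ball. Caps of angular radius $n^{-1/(k+1)}$ have volume of order $1/n$. There is room for $M\asymp n^{(k-1)/(k+1)}$ disjoint antipodal pairs of them.

**A construction for $k\le2$.** Start from $e^{-V}$ with $V$ even and convex. Let $\ell_i$ be the tangent to $V$ at $z_i$, let $0<\eta_i\le1$, and put $B_i=\{V<\ell_i+\eta_i\}$. Use the convex potentials
$$V_\sigma(x)=\max\Big\{V(x),\ \max_i\big(\ell_i(\sigma_ix)+\eta_i\big)\Big\}.$$
The modification on $B_i$ raises $V$ by at most $\eta_i$. By convexity, it raises $V$ by at least $\eta_i/2$ on $(z_i+B_i)/2$. So if $e^{-V}\asymp1$ on $B_i$, its squared Hellinger size is of order $\eta_i^2\operatorname{vol}(B_i)$.

**Case $k=1$.** Take $V(x)=x^2$ and $\eta_i=n^{-2/5}$. The $B_i$ are intervals of length $2n^{-1/5}$, and $M\asymp n^{1/5}$ of them fit in $(0,1)$.

**Case $k=2$.** This is where the logarithm arises. On the unit disc put
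$$s(x)=1-|x|^2,\qquad F=-\log s,\qquad V=\beta F,\qquad\beta=1/\log n,$$
and set $V=\infty$ elsewhere. With $y=1-s(x)/s(z)$, direct calculation gives
$$F(x)-F(z)-\langle\nabla F(z),x-z\rangle=-\log(1-y)-y+\frac{|x-z|^2}{s(z)}.$$
Suppose that $s(z)\le1/2$ and $\theta$ is small. Then the set where this expression is below $\theta$ lies between two sets of the form
$$\Big\{|s(x)-s(z)|\le\kappa\sqrt\theta\,s(z),\quad|\arg x-\arg z|\le\kappa\sqrt{\theta s(z)}\Big\},$$
with absolute constants $\kappa>0$. Its area is of order $\theta s(z)^{3/2}$.

For each dyadic $\delta\in[n^{-1/2},1/2]$, take
$$\theta=(n\beta^2)^{-1/3}\delta^{-1/2},\qquad\eta_i=\beta\theta.$$
Here $\theta\le n^{-1/12}(\log n)^{2/3}\to0$. The upper half of the annulus $\{\delta/2<s<\delta\}$ holds disjoint sets $B_i$ whose number is of order
$$\frac1{\theta\sqrt\delta}=(n\beta^2)^{1/3}.$$
On them $e^{-V}=s^\beta\asymp1$, and $\eta_i^2\operatorname{vol}(B_i)\asymp\beta^2\theta^3\delta^{3/2}=1/n$.

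The number of annuli is of order $\log n$. Therefore
$$M\asymp(n\beta^2)^{1/3}\log n=n^{1/3}(\log n)^{1/3}=nr_2(n).\qquad\blacksquare$$

*Proof of Theorem 2.* The minimax risk is nonincreasing in $n$, so we may assume that $n$ exceeds any constant depending on $\omega$.

Take the product of the families of Lemma 10 on $D_1,\dots,D_m$, times independent standard Gaussians on the other coordinates. This gives densities $f_\sigma\in\mathcal F_G$, indexed by a cube of dimension $M\asymp n\sum_ir_{|D_i|}(n)$. The affinity $1-h^2/2$ is multiplicative over products, so
$$\min\{1,\rho(\sigma,\sigma')/n\}\lesssim h^2(f_\sigma,f_{\sigma'})\lesssim\rho(\sigma,\sigma')/n.$$
In particular, the $n$-sample laws of neighbouring vertices have affinity bounded below. By Assouad's lemma, every estimator $\hat\sigma$ satisfies $\max_\sigma\mathbb E_\sigma\rho(\hat\sigma,\sigma)\gtrsim M$.

Given a density estimator $\bar f$, let $f_{\hat\sigma}$ be a nearest member of the family. Then
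$$4h^2(\bar f,f_\sigma)\ge h^2(f_{\hat\sigma},f_\sigma)\gtrsim\frac{\rho(\hat\sigma,\sigma)}M\min\{1,M/n\}.$$
Taking expectations proves the theorem. ∎

## 9. Proof of Theorem 4(b)

Let $\mu$ be the mean of $P$. Choose $g_j\in\mathcal F_G$ such that the numbers $P\log g_j$ are finite and tend to $\sup_{f\in\mathcal F_G}P\log f$. This is possible because $\mathcal F_G$ contains the product Laplace density.

Almost surely, $P_n\to P$ weakly and uniformly over halfspaces, $\bar X\to\mu$, and $P_n\log g_j\to P\log g_j$ for every $j$. Work on this event, and write $\hat f_n$ as in (1).

Since $P$ has a density, halfspaces meeting a sufficiently small ball about $\mu$ have probability bounded below. As in Step 1 of Lemma 9, (2) bounds the $W_{C,n}$ uniformly near $\mu_C$ for large $n$, and (F2) then bounds $a_n$. The constants $b_n$ are bounded below because $\int\hat f_n=1$. They are bounded above because $-b_n\ge P_n\log\hat f_n\ge P_n\log g_1$.

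So the $\hat f_n$ are uniformly bounded above, and uniformly bounded below on a fixed ball. Their superlevel sets at a fixed small height are convex, contain that ball and have bounded volume. These sets are therefore uniformly bounded, and log-concavity gives a common exponentially decaying envelope.

Every subsequence has a further subsequence along which $a_n$ and $b_n$ converge and each $W_{C,n}$ epi-converges to a convex lower semicontinuous $W_C$. The convergence then also holds almost everywhere [12, Theorems 7.6 and 7.17]. By dominated convergence, $\hat f_n\to f$ in $L^1$ along this subsequence, for some $f\in\mathcal F_G$.

Skorokhod's representation and Fatou's lemma give $\liminf P_nW_{C,n}\ge PW_C$. Hence
$$P\log f\ge\limsup P_n\log\hat f_n\ge\sup_jP\log g_j.$$
Thus $f$ is a maximizer. The geometric-mean argument of Lemma 5 shows that the maximizer is unique, so the whole sequence converges. ∎
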